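\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{qst*}{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathcal K}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}. }
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title{On Bary's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bary conjectured that if the partial sums of order $n_k$ of a non-trivial
trigonometric series tend to zero everywhere, then $n_k$ must grow faster than
exponentially. We show that this is false: such a series exists whenever
$\sum(1-n_k/n_{k+1})^2=\infty$, for instance for $n_k=2^k$. For sequences with
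non-decreasing gaps the condition is sharp, if the convergence is required to be
uniform away from one point. For power series the conjecture is true, and we
determine all the sequences for which uniqueness holds.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Convergence to zero along a subsequence}
Denote the partial sums of a trigonometric series by
\[
S_n(x)=\sum_{|l|\le n}c(l)e^{ilx}.
\]
By Cantor's theorem, if $S_n(x)\to0$ for all $x$ then all the $c(l)$ vanish. Fix
positive integers $n_1<n_2<\dotsb$ and assume only that
\begin{equation}\label{eq:null}
\lim_{k\to\infty}S_{n_k}(x)=0\qquad\forall x.
\end{equation}
In 1950 Kozlov \cite{K50} found a non-trivial series satisfying \eqref{eq:null}
for a suitable $\{n_k\}$. How dense can this sequence be? In 1960 Bary
\cite{B60} gave an example in which $n_k$ grows only slightly faster than
exponentially, and conjectured that this rate cannot be improved. In particular,
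\eqref{eq:null} should force $c\equiv0$ when $n_{k+1}/n_k$ is bounded. We
follow the account of the problem in \cite[\S1.2]{KO21}.

Kozma and Olevskii \cite{KO21} constructed an example with $c(l)\to0$, and
proved that under this extra condition uniqueness holds if
$n_{k+1}=n_k^{1+o(1)}$. For arbitrary coefficients they list Bary's conjecture
as open, and announce uniqueness when $n_{k+1}-n_k=o(\log k)$. We know of no
later progress on it. Earlier, Ash and Wang \cite{AW97} had shown that everywhere
convergence of $S_{2^k}$ is compatible with any subexponential growth of the
coefficients.

We show that the conjecture fails, by a wide margin.

\begin{thm}\label{thm:example}
Assume that
\begin{equation}\label{eq:long}
\sum_k\Big(\frac{n_{k+1}-n_k}{n_{k+1}}\Big)^2=\infty.
\end{equation}
Then there is a non-trivial series satisfying \eqref{eq:null}. The convergence
is uniform on $\delta\le|x|\le\pi$ for every $\delta>0$.
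\end{thm}

Thus one may take $n_k=2^k$, or even $n_k\sim e^{\sqrt k}$. The next result shows
that condition \eqref{eq:long} is not an artifact of the construction. Put
\[
\omega(t)=\max\{n_{k+1}-n_k:\ k=1\text{ or }n_k\le t\}.
\]

\begin{thm}\label{thm:unique}
Assume that $\int_1^\infty\omega(t)t^{-2}\,dt<\infty$. If $S_{n_k}\to0$
uniformly on $\delta\le|x|\le\pi$ for every $\delta>0$, then $c\equiv0$.
\end{thm}

When the gaps $n_{k+1}-n_k$ do not decrease, we have
$\int_{n_1}^\infty\omega(t)t^{-2}dt=\sum(n_{k+1}-n_k)^2/(n_kn_{k+1})$. This is
finite exactly when \eqref{eq:long} fails, so the two theorems match.

\begin{cor*}
Let $n_{k+1}-n_k$ be non-decreasing. A non-trivial series satisfying
\eqref{eq:null} uniformly outside every neighbourhood of $0$ exists if and only
if \eqref{eq:long} holds.
\end{cor*}

Theorem \ref{thm:unique} does use the uniformity. For merely pointwise
convergence, and sequences which fail \eqref{eq:long}, we add nothing to
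\cite{KO21}.

\subsection{Power series}
The same problem is raised in \cite{KO21} for series with $c(l)=0$ for $l<0$. It
is announced there that examples exist with $n_k$ slightly faster than
exponential, and do not exist if $n_{k+1}-n_k\le n_k/\log^2n_k$. We close this
gap. Here Bary's prediction is correct, and convergence is not needed at all
points. We normalise the Lebesgue measure so that $|\T|=1$.

\begin{thm}\label{thm:power}
A non-trivial power series satisfying \eqref{eq:null} exists if and only if
$\sup n_{k+1}/n_k=\infty$. Moreover, if the supremum is finite, then there is an
$\eta>0$, depending only on it, such that a power series with $S_{n_k}\to0$ on a
set of measure $>1-\eta$ is trivial.
\end{thm}

\subsection{The method}
The proof of theorem \ref{thm:unique} uses the quantitative form of Privalov's uniqueness theorem
which Kozma and Olevskii used in \cite{KO13} to study perturbations of almost
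everywhere convergent power series. They shift the spectrum so that a chosen
coefficient becomes the value at the origin of an analytic function. They bound
this function in a Privalov domain by Abel summation, and estimate the
coefficient using harmonic measure.

We apply this scheme to $e^{\pm in_kx}S_{n_k}(x)$. In the setting of theorem
\ref{thm:unique} it shows that the coefficients near $\pm n_k$ are much smaller
than the largest ones, and a second harmonic measure estimate, in the frequency
variable, finishes the proof. In our counterexample the
$c(l)$ are the values of an entire function of zero type which is
small around every $\pm n_k$. Theorem \ref{thm:example} is proved by
constructing such a function. In theorem \ref{thm:power} we use the Privalov
domain directly, with a substitute for Abel summation in the spirit of
Ostrowski's work on overconvergence.

Condition \eqref{eq:long} is the one in Beurling's gap theorem. Its connection
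with functions of zero type which are bounded on a given set is well known, see
\cite{Be80,Ko88,MP10}. Here boundedness on $\{\pm n_k\}$ is not enough, since all
the derivatives must be controlled there too.

Theorems \ref{thm:example}, \ref{thm:unique} and \ref{thm:power} are proved in
\S\ref{sec:example}, \S\ref{sec:unique} and \S\ref{sec:power} respectively.

\section{Lemmas}

The letters $C$ and $c$ denote positive constants which may change from line to
line. In this section they are absolute. An entire function $F$ has \emph{zero
type} if $|F(z)|\le C_\eps e^{\eps|z|}$ for every $\eps>0$. Our first lemma
plays the part of Abel summation.

\begin{lem}\label{lem:sum}
Let $c(l)=F(l)$, where $F$ has zero type. Let $0<\delta\le1$, $a=n+\frac12$, and
assume that $|F(\pm a+z)|\le Ae^{\delta|z|/12}$ for all $z\in\mathbb C$. Then
\[
|S_n(x)|\le\frac{CA}{\delta}e^{a|\im x|}
\]
for all complex $x$ with $|x|\ge\delta$, $|\re x|\le\pi$ and $|\im x|\le1$.
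\end{lem}

\begin{proof}
By Cauchy's inequality on a circle of radius $j/\eps$, the bound
$|F(\zeta+z)|\le Ae^{\eps|z|}$ implies $|F^{(j)}(\zeta)|\le A(e\eps)^j$. Hence
for any $h(w)=\sum h_jw^j$ holomorphic near $0$ we may define
$h(\partial)F=\sum h_jF^{(j)}$. By absolute convergence, products of functions
correspond to compositions of operators, and $e^{b\partial}$ is the shift by $b$.

Take $h(w)=1/(2\sinh\frac{w+ix}2)$. Then
\[
\sum_{|l|\le n}e^{l(w+ix)}=\big(e^{a(w+ix)}-e^{-a(w+ix)}\big)h(w).
\]
Substitute $w=\partial$, apply both sides to $F$ and evaluate at $0$. We get
\[
S_n(x)=e^{iax}\,(h(\partial)F)(a)-e^{-iax}\,(h(\partial)F)(-a).
\]
In the disk $|w|\le\delta/2$ the function $h$ is holomorphic and bounded by
$C/\delta$, so $|h_j|\le(C/\delta)(2/\delta)^j$. Since
$|F^{(j)}(\pm a)|\le A(\delta/4)^j$, the lemma follows.
\end{proof}

The next lemma is the argument of \cite[lemma 2]{KO13} for a domain with a single
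indentation.

\begin{lem}\label{lem:priv}
Let $0<\delta\le\frac12$ and $M\ge0$. Let $P(z)=\sum_{j\ge0}p_jz^j$ be a
polynomial. Assume that $|P(e^{ix})|\le1$ for real $x$ with
$\delta\le|x|\le\pi$, and that $|P(e^{ix})|\le e^M$ on the semicircle
$|x|=\delta$, $\im x\ge0$. Then $|p_j|\le2^je^{C\delta M}$ for all $j$.
\end{lem}

\begin{proof}
Remove from the unit disk the set $\{e^{ix}:|x|\le\delta,\ \im x\ge0\}$. Let $H$
be the harmonic measure, in the whole unit disk, of the arc
$\{e^{ix}:-2\delta\le x\le2\delta\}$. On the image of the semicircle $H\ge c$. So
$\log|P|\le MH/c$ on the boundary of our domain, and by subharmonicity also
inside. On $|z|=\frac12$ we have $H\le C\delta$, and Cauchy's inequality ends
the proof.
\end{proof}

We also need to know that a row of small disks has large harmonic measure.

\begin{lem}\label{lem:disks}
There is a $c_0\in(0,1)$ with the following property. Let $0<w\le g/2$ and
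$\rho\ge g\max\{2,\log(g/w)\}$. Let $\Lambda\subset\mathbb R$ meet every closed
subinterval of $[0,\rho]$ of length $g$. Let $u$ be subharmonic in $\mathbb C$,
with $u\le0$ in the disks $|z-p|\le w$, $p\in\Lambda$. If $u\le A$ in
$|z|\le4\rho$, where $A\ge0$, then $u\le(1-c_0)A$ in $|z|\le\rho$.
\end{lem}

\begin{proof}
Let $N=\lfloor\rho/2g\rfloor$, so that $\rho/g\le4N$. Choose
$p_j\in\Lambda\cap[(2j-1)g,2jg]$ for $1\le j\le N$, and put
\[
V(z)=\sum_{j=1}^N\log\frac{3\rho}{|z-p_j|}.
\]
Then $V\le0$ on $|z|=4\rho$, and $V\ge N\log\frac32$ in $|z|\le\rho$. If
$|z-p_i|=w$ then $|z-p_j|\ge|i-j|g/2$ for $j\ne i$, and therefore
\[
V(z)\le\log\frac{3\rho}g+\log\frac gw+2\sum_{s=1}^N\log\frac{24N}s\le C_1N.
\]
By the maximum principle, $u\le A(1-V/(C_1N))$ in the disk $|z|\le4\rho$ with
the $N$ small disks removed. This gives the claim.
\end{proof}

The last lemma allows us to treat irregular sequences. For an interval $I_k$
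with centre $b_k$ and length $g_k$ write
\begin{equation}\label{eq:q}
q_k(x)=\frac{g_k^2}{(g_k+|x-b_k|)^2}.
\end{equation}

\begin{lem}\label{lem:select}
Any finite family of disjoint intervals $I_k$ has a subfamily which carries at
least half of $\sum g_k^2$, and for which $\sum q_k(x)\le44$ for all real $x$.
\end{lem}

\begin{proof}
Put $s_k=\sum_{i:\,g_i\ge g_k}q_i(b_k)$. If $g_k\le g_i$ and $t\in I_k$ then
$g_i+|t-b_i|\le\frac32(g_i+|b_k-b_i|)$. Hence
\[
\sum_kg_k^2s_k=\sum_ig_i^2\sum_{k:\,g_k\le g_i}\frac{g_k^2}{(g_i+|b_k-b_i|)^2}
\le\sum_ig_i^2\cdot\frac94\int_{\mathbb R}\frac{g_i\,dt}{(g_i+|t-b_i|)^2}
=\frac92\sum_ig_i^2.
\]
We keep the intervals with $s_k\le9$. By Markov's inequality they carry at least
half of the sum.

Fix $x$, put $d_i=g_i+|x-b_i|$, and let $k$ minimise $d_k$ among the intervals
kept. Let $I_i$ be another one of them, or $I_k$ itself. If $g_i\ge g_k$ then
$g_i+|b_k-b_i|\le d_i+d_k\le2d_i$, so $q_i(x)\le4q_i(b_k)$. These terms
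contribute at most $36$. If $g_i<g_k$ then $g_i\le d_k$, and
$d_k+|t-x|\le2d_i$ for $t\in I_i$. These terms contribute at most
$4\int d_k(d_k+|t-x|)^{-2}dt=8$.
\end{proof}

\section{Proof of theorem \ref{thm:example}}\label{sec:example}

Throughout this section $a_k=n_k+\frac12$.

\step1 It is enough to find an entire function $G\not\equiv0$ such that
\begin{equation}\label{eq:G}
\lim_{k\to\infty}\ \sup_{z\in\mathbb C}\,e^{-\eps|z|}\,|G(\pm a_k+z)|=0
\qquad\forall\eps>0.
\end{equation}
Indeed, such a $G$ has zero type. Define
\[
F(z)=G(z+\tfrac12)-G(z-\tfrac12),\qquad c(l)=F(l).
\]
The function $F$ also satisfies \eqref{eq:G}. So by lemma \ref{lem:sum},
$S_{n_k}\to0$ uniformly on $\delta\le|x|\le\pi$, for every $\delta$. At the
remaining point the sum telescopes:
\[
S_{n_k}(0)=G(a_k)-G(-a_k)\to0.
\]
Finally, suppose that $c\equiv0$. Then $G$ is constant on $\mathbb Z+\frac12$,
and by \eqref{eq:G} the constant is zero. For a non-zero function of zero type
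this contradicts Jensen's formula.

\step2 For $n_k=2^k$ there is an explicit solution. We give it first, since it
already refutes the conjecture. Let
\[
G(z)=\prod_{k\ge1}\Big(1-\frac{z^2}{a_k^2}\Big)^{m_k},\qquad
m_k=\lceil2^{k/2}\rceil.
\]
Then $\log|G(z)|\le C\sqrt{|z|}$. The derivatives $G^{(j)}(\pm a_k)$ vanish for
$j<m_k$. For $j\ge m_k$ we have $a_k\le2j^2$, so Cauchy's inequality on a circle
of radius $j^2$ gives
\[
|G^{(j)}(\pm a_k)|\le j!\,e^{Cj}j^{-2j}\le(C/m_k)^j.
\]
Summing the Taylor series we get
$|G(\pm a_k+z)|\le(C/(\eps m_k))^{m_k}e^{\eps|z|}$ as soon as $m_k>C/\eps$. This
is \eqref{eq:G}.

\step3 We turn to a general sequence satisfying \eqref{eq:long}. Let
$I_k=(a_k,a_{k+1})$, with centre $b_k$ and length $g_k$, and let
$\theta_k=g_k/a_{k+1}$. Then $\sum\theta_k^2=\infty$.

Divide the intervals into groups according to the $j$ for which
$2^j\le b_k<2^{j+1}$. In such a group
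$2^{-j-2}g_k\le\theta_k\le2^{-j}g_k$. Apply lemma \ref{lem:select} to every
group, and let $\K$ be the set of all the indices kept. Then
$\sum_{k\in\K}\theta_k^2=\infty$. Until the end of the section, sums and products
run over $\K$ only.

Let $\kappa>0$ be an absolute constant, to be fixed in the next step. For
$K\ge0$ put
\[
\lambda_K=\prod_{k\le K}(1+\kappa\theta_k^2)^{-1}.
\]
For $k\in\K$ we have $\lambda_{k-1}-\lambda_k=\kappa\theta_k^2\lambda_k$. The
divergence of $\sum\theta_k^2$ means that $\lambda_K\searrow0$, and hence
\begin{equation}\label{eq:lambda}
\kappa\sum_{k>K}\lambda_k\theta_k^2=\lambda_K.
\end{equation}
We claim that, with $q_k$ from \eqref{eq:q},
\begin{equation}\label{eq:tail}
\sum_{k>K}\lambda_kq_k(x)\le C\lambda_K\qquad\forall x\in\mathbb R.
\end{equation}
If $b_k>2|x|$ then $q_k(x)\le4\theta_k^2$, and \eqref{eq:lambda} applies. The
intervals with $b_k\le|x|/2$ lie in $[0,|x|]$, so for them
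$\sum q_k(x)\le4x^{-2}\sum g_k^2\le4$. The remaining intervals belong to at most
three groups, and lemma \ref{lem:select} applies.

\step4 We now construct a subharmonic function which will serve as a majorant
for $\log|G|$. Fix a smooth $\varphi\not\equiv0$ supported in
$[-\frac14,\frac14]$ with $0\le\varphi\le1$. Let
$\varphi_k(t)=g_k\varphi((t-b_k)/g_k)$, and let $U_k$ be the Poisson integral of
$\varphi_k$ in the upper half-plane, extended to $\mathbb C$ as an even function
of $y=\im z$. The $y$-derivative of the Poisson kernel is bounded by
$1/(\pi x^2)$, and $\varphi$ is smooth. So, by scaling,
\begin{equation}\label{eq:slope}
|\partial_yU_k(x+iy)|\le C_1q_k(x),\qquad y\ge0,
\end{equation}
where the derivative at $y=0$ is taken from above. Further,
\begin{equation}\label{eq:positive}
\partial_yU_k(x)=\frac1\pi\int\frac{\varphi_k(t)}{(t-x)^2}\,dt>0,\qquad
x\in\mathbb R\setminus I_k.
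\end{equation}
Define
\[
v(z)=\sum_k\lambda_k\big(U_k(z)+U_k(-z)\big).
\]
Let $a$ be any of the points $\pm a_j$. On the real line, the part of this sum
with $k>K$ is at most $4\lambda_K|t-a|$, because $\varphi_k\le g_k$ and
$\varphi_k$ lives on the middle half of $I_k$. By \eqref{eq:tail} and
\eqref{eq:slope}, the $y$-derivative of the same part is at most $C\lambda_K$ in
absolute value. So this part is at most $C\lambda_K|z|$ at the point $a+z$. The
part with $k\le K$ is bounded. Thus the series converges locally uniformly, and
for every $\eps>0$,
\begin{equation}\label{eq:v}
v(\pm a_j+z)\le C_\eps+\eps|z|\qquad\forall j,\ \forall z.
\end{equation}

The function $v$ is harmonic off the real line. Its distributional Laplacian is
the measure $2\nu(x)\,dx$ on this line, where $\nu(x)=\partial_yv(x)$ is
continuous and even. Let us check that $\nu\ge0$. If $|x|$ is in none of the
$I_k$, $k\in\K$, then $\nu(x)>0$ by \eqref{eq:positive}. Let $x\in I_k$,
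$k\in\K$. Then only one term can be negative, and it is at least
$-C_1\lambda_k$. For $j>k$, formula \eqref{eq:positive} gives
$\partial_yU_j(x)\ge c_1\theta_j^2$ with $c_1=\pi^{-1}\int\varphi$. Hence
\[
\nu(x)\ge-C_1\lambda_k+c_1\sum_{j>k}\lambda_j\theta_j^2.
\]
We take $\kappa=c_1/C_1$, and then the right-hand side is zero by
\eqref{eq:lambda}. So $v$ is subharmonic.

\step5 Since $\nu>0$ on $[0,1]$, the continuous function
\[
v_1(z)=Av(z)-4\int_0^1\log|z-t|\,dt
\]
is subharmonic if the constant $A$ is large enough. We use a theorem of
H\"ormander \cite[theorem 4.4.4]{H90}: if $\psi$ is subharmonic in $\mathbb C$ and
$e^{-\psi}$ is integrable near $0$, then there is an entire function $G$ with
$G(0)=1$ and $\int_{\mathbb C}|G|^2e^{-\psi}(1+|z|^2)^{-3}<\infty$.

Apply it with $\psi=2v_1$. The mean value inequality in disks of radius $1$, and
the bound $\int_0^1\log|z-t|\,dt\ge\log(1+|z|)-C$, give
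\[
|G(z)|\le\frac{C}{1+|z|}\exp\Big(A\max_{|\zeta-z|\le1}v(\zeta)\Big).
\]
Now $(1+|a+z|)^{-1}\le(1+|z|)/(1+|a|)$. Together with \eqref{eq:v} this shows
that for every $\eps>0$,
\[
|G(\pm a_k+z)|\le\frac{C_\eps}{a_k}e^{\eps|z|}\qquad\forall k,\ \forall z.
\]
So \eqref{eq:G} holds, and the theorem follows from step 1.\qed

\section{Proof of theorem \ref{thm:unique}}\label{sec:unique}

Note that $\omega$ is non-decreasing, so the assumption implies
$\omega(t)=o(t)$. We will use three classical facts.
\begin{enumerate}
\item[(a)] \emph{A trigonometric polynomial with $N$ non-zero terms which is
bounded by $1$ on $[1,\pi]$ has coefficients bounded by $C^N$.} This is Tur\'an's
lemma, see \cite{N93}.
\item[(b)] \emph{Let $\Omega\ge0$ be non-decreasing, with
$\int_1^\infty\Omega(t)t^{-2}dt<\infty$. For every $\delta>0$ there is a
continuous $\chi$, supported in $[-\delta,\delta]$ and equal to $1$ near $0$, with
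$|\widehat\chi(t)|\le C_\delta e^{-\Omega(|t|)}$ on $\mathbb R$.} This follows
from Ingham's theorem \cite{I34} by convolving with the indicator of an interval.
Here $\widehat\chi(\zeta)=\frac1{2\pi}\int\chi(x)e^{-i\zeta x}dx$.
\item[(c)] \emph{If $F$ is entire of exponential type at most $\tau$ and
$\int\log^+|F(t)|(1+t^2)^{-1}dt<\infty$, then for $y\ne0$,}
\[
\log|F(x+iy)|\le\tau|y|+\frac1\pi\int\frac{|y|\log|F(t)|}{(t-x)^2+y^2}\,dt.
\]
See \cite[chapter III]{Ko88}.
\end{enumerate}

\step1 We first show that the coefficients are the values of a function of zero
type. The polynomials $S_{n_{k+1}}-S_{n_k}$ are uniformly bounded on $[1,\pi]$,
so by (a), $|c(l)|\le Ce^{C_2\omega(|l|)}$. Take $0<\delta<\pi$, and let $\chi$ be
given by (b) with $\Omega(t)=2C_2\omega(2t)+6\log(1+t)$. At least half of the
mass of the Poisson kernel centred at $t$ lies on $\{s:|s|\ge|t|\}$, so (c) gives
\[
|\widehat\chi(t+iy)|\le C_\delta e^{\delta|y|-\Omega(|t|)/2}.
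\]
Define $F(\zeta)=\sum_lc(l)\widehat\chi(\zeta-l)$. Estimating separately the
terms with $|l|\le2|\zeta|$ and the others, we see that $F$ is entire and
\begin{equation}\label{eq:apriori}
|F(\zeta)|\le C_\delta\exp\big(\delta|\im\zeta|+C_2\omega(2|\zeta|)\big).
\end{equation}
Since $(1-\chi)S_{n_k}\to0$ uniformly on $[-\pi,\pi]$,
\[
F(\zeta)=\lim_{k\to\infty}\frac1{2\pi}\int_{-\pi}^\pi\chi S_{n_k}e^{-i\zeta x}dx
=\lim_{k\to\infty}\frac1{2\pi}\int_{-\pi}^\pi S_{n_k}e^{-i\zeta x}dx.
\]
So $F$ does not depend on $\delta$, and hence has zero type. The same formula
shows that $F(l)=c(l)$.

If $F$ is bounded on $\mathbb R$, then by (c) and Liouville's theorem it is a
constant. In this case $|S_n(\pi)|=|F(0)|$ for all $n$, so $F\equiv0$. From now
on we assume that $F$ is unbounded on $\mathbb R$, and derive a contradiction.

\step2 Put
\[
m(R)=\max_{-R\le t\le R}\log^+|F(t)|,\qquad
D(R)=\int_R^\infty\frac{m(t)}{t^2}\,dt.
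\]
Then $m(R)\to\infty$. By \eqref{eq:apriori} $D$ is finite, so $0<D(R)\searrow0$.
Also $m(R)\le RD(R)$. For $|x|\le2R$, (c) gives
\[
\log|F(x+iy)|\le m(4R)+3|y|D(4R).
\]
For $|x|>2R$ we use this with $|x|/2$ in place of $R$, and get the bound
$(2|x|+3|y|)D(4R)$. Together these imply
\begin{equation}\label{eq:growth}
\log|F(a+z)|\le m(4R)+5D(R)|z|,\qquad-R\le a\le R,\ z\in\mathbb C.
\end{equation}

Our goal is the inequality
\begin{equation}\label{eq:main}
m(R/2)\le\tfrac1{16}m(4R)+C\omega(R)D(R)\log\frac1{D(R)}
\end{equation}
for all large $R$. In the next two steps we abbreviate $M=m(4R)$, $D=D(R)$ and
$\omega=\omega(R)$.

\step3 Let $\delta\in(0,\frac12)$ be a small absolute constant, to be fixed in
step 4. Put
\[
w=\lceil\delta M\rceil,\qquad\Lambda=\{\pm n_k:\ w\le n_k\le R-1\}.
\]
We claim that there is an absolute constant $C_3$, independent of $\delta$, such
that for $R$ large,
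\begin{equation}\label{eq:window}
\log|F(z)|\le C_3\delta M\qquad\text{whenever }|z-p|\le w,\ p\in\Lambda.
\end{equation}

We treat $p=-n$, where $n=n_k$. The other sign follows by replacing $x$ with
$-x$. Let $A_\delta\ge1$ bound all the $|S_{n_k}|$ on $\delta\le|x|\le\pi$, and
define a polynomial $P$ by
\[
P(e^{ix})=A_\delta^{-1}e^{inx}S_n(x).
\]
For $R$ large, $5D\le\delta/12$. So \eqref{eq:growth} and lemma \ref{lem:sum}
give $|P(e^{ix})|\le Ce^M/\delta\le e^{2M}$ on the semicircle $|x|=\delta$,
$\im x\ge0$. The coefficients of $P$ are $A_\delta^{-1}F(p+j)$, $0\le j\le2n$.
Therefore, by lemma \ref{lem:priv},
\[
|F(p+j)|\le B:=A_\delta2^we^{C\delta M},\qquad0\le j<w.
\]

To pass from these $w$ points to the disk $|z-p|\le w$, interpolate $F$ at them
by a polynomial $L$ of degree less than $w$. By Lagrange's formula, in this disk
\[
|L(z)|\le B\sum_{j=0}^{w-1}\frac{(2w)^{w-1}}{j!\,(w-1-j)!}\le(4e)^wB.
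\]
Let $T=e^{2/\delta}$ and write Hermite's formula for the remainder on the circle
$|\zeta-p|=(2T+1)w$:
\[
F(z)-L(z)=\frac1{2\pi i}\oint\frac{F(\zeta)}{\zeta-z}
\prod_{j=0}^{w-1}\frac{z-p-j}{\zeta-p-j}\,d\zeta.
\]
By \eqref{eq:growth} this is at most $2T^{-w}\exp(M+5D(2T+1)w)$ in absolute
value. Since $T^{-w}\le e^{-2M}$ and $D\to0$, it is at most $2$ for $R$ large. As
$M\to\infty$ and $A_\delta$ does not depend on $R$, \eqref{eq:window} follows.

\step4 Fix $\delta$ and an integer $s$ so that
$C_3\delta+(1-c_0)^s\le\frac1{32}$, where $c_0$ is from lemma \ref{lem:disks}.
If $M\le\omega D$ then \eqref{eq:main} is obvious, so assume that $M>\omega D$.
Put
\[
g=2\omega+2w,\qquad\rho=g\max\{2,\log(g/w)\}.
\]
If $\omega\le w$ then $\rho\le8w$. If $\omega>w$ then $g\le4\omega$ and
$g/w\le4/(\delta D)$. In both cases
\begin{equation}\label{eq:rho}
\rho\le C\big(w+\omega\log(1/D)\big).
\end{equation}
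Note that $w=o(R)$, because $M\le4RD$. So if $4^s\rho>R/4$ then
$\omega\log(1/D)\ge cR$, and \eqref{eq:main} follows from $m(R/2)\le RD$. We may
therefore assume that $4^s\rho\le R/4$.

For $R$ large, $\Lambda$ meets every closed subinterval of
$[-\frac34R,\frac34R]$ of length $g$. Indeed, its central gap has length at most
$2w+2\omega$, and its other gaps have length at most $\omega=o(R)$. Fix a real $t$
with $|t|\le R/2$, and examine
\[
u(z)=\log|F(t+z)|-C_3\delta M.
\]
By \eqref{eq:window}, $u\le0$ in the disks of radius $w$ around the points of
$\Lambda-t$. By \eqref{eq:growth}, $u\le M+5\cdot4^sD\rho$ in $|z|\le4^s\rho$.
Apply lemma \ref{lem:disks} with the radii $4^{s-1}\rho,\dotsc,4\rho,\rho$ in
turn. We obtain
\[
\log|F(t)|\le C_3\delta M+(1-c_0)^s(M+5\cdot4^sD\rho)\le\tfrac1{32}M+CD\rho.
\]
Finally use \eqref{eq:rho}, and the fact that $Dw=o(M)$. This proves
\eqref{eq:main}.

\step5 Write $\psi(r)=r\log(1/r)$, a function which increases on $(0,1/e)$.
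Integrating \eqref{eq:main} against $dR/R^2$ over a half-line gives
\[
\tfrac12D(R/2)\le\tfrac14D(4R)+C\int_R^\infty\frac{\omega(t)}{t^2}\psi(D(t))\,dt.
\]
Since $D$ decreases, for all large $R$,
\[
D(R)\le Y(R):=4C\int_R^\infty\frac{\omega(t)}{t^2}\psi(D(t))\,dt.
\]
The function $Y$ is positive and tends to $0$. On the other hand, for almost
every large $R$,
\[
\frac{d}{dR}\log\log\frac1{Y(R)}=\frac{-Y'(R)}{\psi(Y(R))}
\le4C\,\frac{\omega(R)}{R^2}.
\]
The right-hand side is integrable, so $Y$ is bounded away from $0$. This
contradiction proves the theorem.\qed

\begin{qst*}
Does theorem \ref{thm:unique} remain true if uniform convergence is replaced by
\eqref{eq:null}? We do not know this even for $n_k=k^2$.
\end{qst*}

\section{Proof of theorem \ref{thm:power}}\label{sec:power}

In this section we regard $S_n$ as a polynomial in $z=e^{ix}$. Steps 1--3 prove
uniqueness when $n_{k+1}/n_k$ is bounded, and step 4 gives the example.

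\step1 Passing to a subsequence, we may assume that
$2n_k\le n_{k+1}\le Bn_k$, where $B$ is twice the original supremum. Let
$S_{n_k}\to0$ on a set of measure $>1-\eta$. By Egorov's theorem there is a
compact $E\subset\T$ with $|E|>1-\eta$ such that
$\alpha_k:=\max_E|S_{n_k}|\to0$.

Let $\mu$ be the equilibrium measure of $E$, and let
\[
h(z)=\int\log|z-\zeta|\,d\mu(\zeta)-\log\capa E.
\]
The function $h$ is subharmonic and non-negative, and it vanishes on $E$ outside
a polar set, hence almost everywhere on $E$. By Bernstein's lemma, every
polynomial $P$ of degree at most $N$ satisfies
\begin{equation}\label{eq:bernstein}
|P(z)|\le e^{Nh(z)}\max_E|P|,\qquad|z|<1.
\end{equation}
For these facts see \cite[\S3.3, \S5.5]{R95}.

\step2 We show that $h$ is small in many Privalov cones
$Q_\zeta=\conv(\{\zeta\}\cup\{|z|\le\frac12\})$. Differentiating the definition
of $h$, we find that the Poisson integral of $\mu$ equals $1-2r\partial_rh$,
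where $r=|z|<1$.

At almost every $\zeta\in E$ we have $h(r\zeta)\to h(\zeta)=0$ as $r\to1$, by
upper semicontinuity. By Fatou's theorem $\partial_rh(r\zeta)$ also has a limit,
and this limit cannot be positive, since $h\ge0$. So the density of $\mu$ is at
least $1$ almost everywhere on $E$. As $\mu$ is a probability measure, its
difference from the Lebesgue measure has total variation at most $2\eta$.

The Poisson integral of this difference is $-2r\partial_rh$. By the weak type
inequality for the radial maximal function,
$\sup_r|r\partial_rh(r\zeta)|\le\sqrt\eta$ for all $\zeta$ outside a set of
measure $C\sqrt\eta$. Hence, if $\eta$ is small, there is a compact $E'\subset E$
of positive measure such that
\[
h(r\zeta)\le\sqrt\eta\,\log(1/r),\qquad\zeta\in E',\ 0<r<1.
\]
Now $h$ is harmonic and non-negative in the disk, and a point $z\ne\zeta$ of
$Q_\zeta$ is at a bounded hyperbolic distance from
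$\max\{|z|,\frac12\}\zeta$. Harnack's inequality gives
$h(z)\le C\sqrt\eta\,(1-|z|)$. We fix $\eta=\eta(B)$ so small that
\begin{equation}\label{eq:cone}
h(z)\le\frac{1-|z|}{2B},\qquad z\in\Pi:=\bigcup_{\zeta\in E'}Q_\zeta.
\end{equation}

\step3 The difference $S_{n_{k+1}}-S_{n_k}$ is $z^{n_k}$ times a polynomial of
degree at most $Bn_k$. By \eqref{eq:bernstein} and \eqref{eq:cone},
\[
|S_{n_{k+1}}(z)-S_{n_k}(z)|\le(\alpha_k+\alpha_{k+1})e^{-n_k(1-|z|)/2},
\qquad z\in\Pi.
\]
So $S_{n_k}$ converges to a function $f$, uniformly on $\Pi\cap\{|z|\le r\}$ for
every $r<1$. Given $z\in\Pi$ with $|z|<1$, let $K=K(z)$ be the first index with
$n_K(1-|z|)\ge1$. Then $n_K(1-|z|)\le\max\{B,n_1\}$, so \eqref{eq:bernstein} and
\eqref{eq:cone} give $|S_{n_K}(z)|\le C\alpha_K$. We add the differences with
$k\ge K$, using $n_{k+1}\ge2n_k$, and get
\[
|f(z)|\le C\sup_{k\ge K(z)}\alpha_k.
\]
The right-hand side tends to $0$ as $|z|\to1$. Thus $f$, extended by zero to
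$E'$, is continuous on $\Pi$ and holomorphic in its interior.

This interior is a Jordan domain with rectifiable boundary. By the theorem of
F.~and M.~Riesz, $E'$ has positive harmonic measure in it, see
\cite[\S III.D]{Ko98}. The subharmonic function $\log|f|$ is bounded above and
equals $-\infty$ on $E'$, so $f\equiv0$. Since $S_{n_k}\to f$ uniformly on
$|z|\le\frac12$, all the $c(l)$ vanish.

\step4 Assume now that $\sup n_{k+1}/n_k=\infty$. We construct polynomials $P_j$
inductively, starting from $P_0=1$. Let $J_j=\{e^{ix}:1/j\le x\le2\pi\}$. These
are proper closed arcs which increase to the whole circle. By Runge's theorem
there is a polynomial $W$ with $W(0)=1$ and $|W|\le\frac18$ on $J_j$. For
$n\ge1$ put
\[
R_n=\sum_{i=0}^n\binom{2n+1}{i}(1-W)^iW^{2n+1-i}.
\]
By the binomial formula, $1-R_n$ is divisible by $(1-W)^{n+1}$, and hence by
$z^{n+1}$. On $J_j$ we have
$|R_n|\le4^n(\frac98)^n8^{-n-1}\le(\frac9{16})^n$.

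Choose $k=k(j)$, larger than the indices chosen before, such that
\[
n_k\ge\deg P_{j-1},\qquad n_{k+1}\ge n_k+(2n_k+1)\deg W,\qquad
(\tfrac9{16})^{n_k}\max_\T|P_{j-1}|\le\frac1j.
\]
Define $P_j=P_{j-1}R_{n_k}$. Then $|P_j|\le1/j$ on $J_j$, and the spectrum of
$P_j-P_{j-1}$ lies in $(n_k,n_{k+1}]$. The coefficients of the $P_j$ therefore
stabilise, and define a power series with $c(0)=1$. For this series
$S_{n_k}=P_j$ whenever $k(j)<k\le k(j+1)$. Every point of $\T$ belongs to $J_j$
for all large $j$, so \eqref{eq:null} holds.\qed

\begin{rem*}
The number $\eta$ must depend on the supremum. Indeed, carry out step 4 with one
fixed arc $J\ne\T$, a fixed $W$, and $n_{k+1}=n_k+(2n_k+1)\deg W$, using every
$k$. The result is a non-trivial power series with bounded ratios
$n_{k+1}/n_k$, for which $S_{n_k}\to0$ on $J$.
\end{rem*}

\end{document}
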